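# Linear perimeter growth for simply connected vortex patches without symmetry or smallness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brownfield constructed a smooth simply connected Euler vortex patch in the plane whose perimeter grows at least linearly in time. His example is three-fold symmetric, is $L^1$-close to a disk, and has very long arms. We prove a lower bound on the perimeter that holds for every smooth simply connected patch. It gives linear growth under a single inequality between energy and angular momentum, with no symmetry and no closeness to an equilibrium. Consequently, linear growth holds on an open dense set of patches in a weighted $L^1$ topology. Near the disk we find the sharp threshold for the ratio of energy deficit to excess angular momentum that forces linear growth. This gives analytic star-shaped examples, with initial perimeter less than $15$, whose boundaries are arbitrarily close to the unit circle in Hausdorff distance.

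## 1. Introduction

A *patch* is a bounded open set $\Omega_0\subset\mathbb R^2$ whose boundary is a $C^\infty$ Jordan curve. In particular, patches are simply connected. Let $\mathbf 1_{\Omega_t}$ be the solution of the two-dimensional Euler equation with initial vorticity $\mathbf 1_{\Omega_0}$. It exists globally [18], and $\partial\Omega_t$ stays smooth [4]. Spatial dilation is a symmetry of the equation, so unless stated otherwise we assume $|\Omega_0|=\pi$. We write $B_R=\{|x|<R\}$ and $B=B_1$.

### Previous results

Choi and Jeong [5] obtained perimeter growth on arbitrarily long finite time intervals. Drivas, Elgindi and Jeong [6] gave an example with several components whose perimeter grows linearly for all time, and asked about the simply connected case.

Brownfield [1, Theorem 1.4] gave a simply connected example. To my knowledge this is the best previous infinite-time result for such patches. His argument needs rotational symmetry, energy close to that of the disk, and very long arms.

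More recently, Fan, Guo and Luo [7] constructed simply connected patches whose diameter grows by an arbitrarily large factor in finite time.

### New results

Define the geometric mean distance $\ell$ and the root mean square distance $\sigma$ by
$$
\log \ell=\frac1{\pi^2}\iint_{\Omega_t\times\Omega_t}\log|x-x'|\,dx\,dx',\qquad 
\sigma^2=\frac1{\pi^2}\iint_{\Omega_t\times\Omega_t}|x-x'|^2\,dx\,dx'.
$$
Both are conserved: the pseudo-energy is $-\frac\pi2\log\ell$, and the angular momentum about the centre of mass is $\frac\pi2\sigma^2$.

**Theorem A.** *There is an absolute constant $N$ with the following property. Let $\Omega_0$ be any patch of area $\pi$, and put $\rho=(e\ell)^N$. Then there is $C_0=C_0(\Omega_0)$ such that for all $T\ge0$,*
$$
\operatorname{Per}(\Omega_T)\ \ge\ 105\int_0^T\Big(\frac2\rho-\frac1{\operatorname{diam}\Omega_t}\Big)dt-C_0 .
$$
*In particular, since $\operatorname{diam}\Omega_t\geq\sigma$,*
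$$
\sigma\ge (e\ell)^N\quad\Longrightarrow\quad \operatorname{Per}(\Omega_T)\ge 105\,(e\ell)^{-N}\,T-C_0\quad\text{for all }T\geq 0 .
$$

The theorem applies at every energy level and uses no stability result. The exponent cannot be less than $1$: long Kirchhoff ellipses rotate rigidly, and they have $\ell\le\sigma$ with $\sigma$ arbitrarily large.

**Corollary B (linear growth is generic).** *Fix $0<p<2$, and give the set of all patches, of any area, the metric*
$$d_p(\Omega,\Omega')=\int_{\Omega\triangle\Omega'}(1+|x|^p)\,dx .$$
*The patches with $\liminf_{t\to\infty}\operatorname{Per}(\Omega_t)/t>0$ contain an open dense set.*

Near the disk we obtain a sharp criterion. The unit disk has $\log\ell=-\frac14$ and $\sigma=1$. Put
$$
\delta=\log\ell+\tfrac14,\qquad J=\tfrac12(\sigma^2-1).
$$
For an integer $m\ge2$, call a patch *$m$-admissible* if it has area $\pi$, has centre of mass $0$, and, when $m\ge3$, is invariant under rotation by $2\pi/m$. **No symmetry is required when $m=2$.**

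**Theorem C.** *Let $m\ge2$ and $0<\kappa<1-\frac1m$. There are $\delta_0,c>0$, depending only on $m$ and $\kappa$, such that every $m$-admissible patch $\Omega_0\neq B$ with*
$$\delta\le\delta_0,\qquad \delta\le\kappa J$$
*satisfies $\operatorname{Per}(\Omega_T)\ge cT-C_0(\Omega_0)$ for all $T\ge0$. The statement is false for every $\kappa>1-\frac1m$.*

The case $m=2$ already contains the examples of [1], for which $\delta$ is small and $J$ is large. Theorem C also allows $J$ to be arbitrarily small, so long arms are unnecessary.

**Corollary D.** *Let $c_n$ be the mean value of $\cos^{2n}$. For every $m\ge8$ and all sufficiently large $n$, the analytic star-shaped patch*
$$
\Omega_0=\Big\{re^{i\theta}:\ r^2<1+\tfrac8m\big(\cos^{2n}(m\theta/2)-c_n\big)\Big\}
$$
*has boundary contained in $\{|r-1|\le 4/m\}$, has perimeter less than $15$, and satisfies $\liminf_{t\to\infty}\operatorname{Per}(\Omega_t)/t>0$.*

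The rate in all these results is linear, as in [1]. We make no claim about superlinear growth, and the perturbations in Corollary D are not small in $C^1$.

### Method and credit

We measure how particles outside the patch wind around a particle $y$ inside it, and then average over $y$. The twisting estimate of [6], on which [1] relies, is not used.

* Sections 3 and 4 show that a drop in the stream function between two circles around $y$ forces some exterior particle to wind quickly. Lemma 1 is a finite-time planar form of results of Polterovich [12], Vichery [15] and Viterbo [16]. We prove it directly, using a discrete action in the style of Chaperon [3] and the linking argument of the saddle point theorem [13].
* Section 5 converts winding into perimeter. It is a version, with a moving centre, of Brownfield's "bucket" argument. The idea of using angular momentum to keep part of the patch far away is also his.
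* Section 6 supplies what replaces symmetry and stability: on average, the particles of any patch can be followed by slowly moving centres. The construction is a smoothed form of convex clustering [10], combined with the usual symmetrization of the Biot–Savart kernel (see, for example, [11]).
* Section 7 treats patches near the disk. Its Fourier computation is in the spirit of [14, 17].

## 2. Conventions

Write $v\wedge x=v_1x_2-v_2x_1$. The vector field of a Hamiltonian $h$ is $\xi_h=(\partial_2h,-\partial_1h)$, so $x\mapsto v\wedge x$ generates translation with velocity $v$. The fluid velocity is
$$
u_t=\xi_{\psi_t},\qquad \psi_t(x)=-\frac1{2\pi}\int_{\Omega_t}\log|x-x'|\,dx'.
$$
It is jointly continuous, and log-Lipschitz in $x$ uniformly in $t$. Trajectories are unique, and the flow consists of area-preserving homeomorphisms. By rearrangement,
$$
\frac1{2\pi}\int_A\frac{dx'}{|x-x'|}\le\Big(\frac{|A|}\pi\Big)^{1/2}. \tag{1}
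$$
In particular $|u_t|=|\nabla\psi_t|\le1$ for $t\geq0$.

The position at time $t$ of the particle initially at $y$ is denoted $y_t$. Dots denote time derivatives. For $z\ne y$, let $w(z,y;t,t')$ be the increment of a continuous branch of $\arg(z_\tau-y_\tau)$ over $t\le\tau\le t'$. For $y\in\Omega_0$ put
$$
W(y,T)=\sup_{z\notin\overline{\Omega_0}}w(z,y;0,T).
$$
This is lower semicontinuous in $y$, hence measurable.

The symbols $\mathbb E$ and $\mathbb P$ refer to independent uniform points $y,y'\in\Omega_0$, and $\mathbb E'$ averages over $y'$ only. Thus $y_t,y'_t$ are independent and uniform in $\Omega_t$. Constants $C$ are absolute. Constants $C_0$ may depend on $\Omega_0$ and on fixed parameters, but never on $y$ or $T$.

## 3. An orbit with large rotation

**Lemma 1.** *Let $I$ be a compact time interval. Let $H(t,\theta,s)$ on $I\times\mathbb R^2$ be measurable in $t$, $C^1$ in $(\theta,s)$, and $2\pi$-periodic in $\theta$. Assume that $H$ and $\nabla H$ are bounded, and that $\nabla H(t,\cdot)$ has a modulus of continuity independent of $t$. For $s_1<s_2$ put*
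$$
\Lambda=\int_I\Big(\min_\theta H(t,\theta,s_1)-\max_\theta H(t,\theta,s_2)\Big)dt .
$$
*Then the system $\dot\theta=-\partial_sH$, $\dot s=\partial_\theta H$ has a Lipschitz solution on $I$, with initial value of $s$ in $[s_1,s_2]$, along which the increment of $\theta$ is at least $\Lambda/(s_2-s_1)$.*

*Proof.* Divide $I$ into $n$ equal intervals $I_k$. Let $H^n$ be the mollification of $H$ in $(\theta,s)$ at scale $1/n$, and let $h_k=\int_{I_k}H^n\,dt$. Then
$$
\Lambda_n:=\sum_{k=1}^n\Big(\min_\theta h_k(\theta,s_1)-\max_\theta h_k(\theta,s_2)\Big)\ge\Lambda-O(1/n).
$$
For $q\in\mathbb R^n$ define $\theta_0,\dots,\theta_n$ by $\theta_n=0$ and $\theta_k-\theta_{k-1}=q_k$. For $v\in[s_1,s_2]$ and $p\in\mathbb R^n$ set
$$
A(v,p,q)=p\cdot q+\sum_{k=1}^nh_k(\theta_{k-1},v+p_k).
$$
Below, $\nabla A$ is the gradient in $(p,q)$. With $p_0=0$, the equation $\nabla A=0$ is equivalent to
$$
\theta_k-\theta_{k-1}=-\partial_sh_k(\theta_{k-1},v+p_k),\qquad p_k-p_{k-1}=\partial_\theta h_k(\theta_{k-1},v+p_k) \tag{2}
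$$
for $1\le k\le n$. At such a point, $\partial_vA=-(\theta_n-\theta_0)$.

We claim that for each $\alpha<\Lambda_n/(s_2-s_1)$ there are $v\in[s_1,s_2]$ and a solution of (2) with $\theta_n-\theta_0\ge \alpha$.

Suppose not. Then $\nabla A\neq0$ on the closed set $\{\partial_vA+\alpha\le0\}$. Since $\nabla A-(q,p)$ is bounded, $|\nabla A|$ has a positive lower bound on this set. Since $\partial_vA$ is bounded, there is $\mu>0$ such that
$$
\partial_vA+\alpha+\mu|\nabla A|^2\ge0\quad\text{everywhere}.
$$
Hence $A+\alpha v$ is nondecreasing along solutions of $\frac{d}{dv}(p,q)=\mu\nabla A$.

Fix $\varepsilon>0$ and start this equation at $v=s_1$ from $(p,q)=(\varepsilon\zeta,\zeta)$, where $\zeta\in\mathbb R^n$. The equation is a bounded perturbation of the linear system $\frac d{dv}(p,q)=\mu(q,p)$. Therefore, at $v=s_2$, with $\nu=\mu(s_2-s_1)$,
$$
p+\varepsilon q=\big(2\varepsilon\cosh\nu+(1+\varepsilon^2)\sinh\nu\big)\zeta+(\text{a bounded continuous function of }\zeta).
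$$
By Brouwer's theorem we can choose $\zeta$ so that $p=-\varepsilon q$ at $v=s_2$.

Let $K$ be a Lipschitz constant in $p$ for $A-p\cdot q$. Since $\varepsilon x^2-K\varepsilon x\ge-\varepsilon K^2/4$, the initial and final values of $A$ on this solution satisfy
$$
A\big|_{v=s_1}\ge\sum_k\min_\theta h_k(\theta,s_1)-\frac{\varepsilon K^2}4,\qquad 
A\big|_{v=s_2}\le\sum_k\max_\theta h_k(\theta,s_2)+\frac{\varepsilon K^2}4 .
$$
Monotonicity gives $\Lambda_n\le \alpha(s_2-s_1)+\varepsilon K^2/2$. This is false for small $\varepsilon$, which proves the claim.

Apply the claim with $\alpha=\Lambda_n/(s_2-s_1)-1/n$. Interpolate the points $(\theta_k,v+p_k)$ linearly in time, and shift $\theta$ by a multiple of $2\pi$ so that it starts in $[0,2\pi]$. By (2) these paths are uniformly Lipschitz, so a subsequence converges uniformly. Since $\nabla H^n\to\nabla H$ uniformly, summing (2) shows that the limit solves the integral form of the system. It has the required properties. ∎

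## 4. Exterior particles that wind quickly

Let $\Pi$ be the nearest-point projection onto $\overline B$.

**Proposition 2.** *Let $y\in\Omega_0$, let $b:[0,T]\to\mathbb R^2$ be Lipschitz, and put $a(t)=y_t+b(t)$.*

*(i) If $\lambda\ge2$ and $|b|\le2\lambda$, then*
$$
\big(8\lambda^2-\tfrac92\big)W(y,T)\ge\int_0^T\Big(\psi_t(y_t)-\max_{|x|=4\lambda}\psi_t(a+x)-6-5\lambda|\dot a|-\tfrac12\,b\wedge\dot y_t\Big)dt-C_0 .
$$
*(ii) If $1<r_1<r_2\le2$ and $b(t)=-\Pi(y_t)$, then*
$$
\frac{r_2^2-r_1^2}2\,W(y,T)\ge\int_0^T\Big(\min_{|x|=r_1}\psi_t(a+x)-\max_{|x|=r_2}\psi_t(a+x)-4|\dot a|\Big)dt-C_0 .
$$
*Here $C_0$ depends only on $\Omega_0$ and $\lambda$ in (i), and only on $\Omega_0,r_1,r_2$ in (ii).*

*Proof.* **Step 1: negative times.** For $-1\le t<0$ choose a smooth compactly supported Hamiltonian, also denoted $\psi_t$, whose flow carries $B$ at time $-1$ onto $\Omega_0$ at time $0$.

To see that one exists, take a Riemann map $F:B\to\Omega_0$. It extends to a diffeomorphism of the closures. The maps
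$$\zeta\mapsto\tau F(0)+\frac{F(\tau\zeta)-F(0)}{\tau},\qquad 0\le\tau\le1,$$
give a smooth family of patches joining a centred disk to $\Omega_0$. Dilate each of them to area $\pi$. The normal velocity of the boundary then has mean zero, so it is the tangential derivative of a smooth function on the boundary. Extend this function smoothly to the plane, with compact support.

All trajectories are now defined for $t\ge-1$. We extend $b$ to $[-1,0]$ by $b(t)=(1+t)b(0)$ in case (i), and by $b(t)=-\Pi(y_t)$ in case (ii).

**Step 2: moving coordinates.** Choose a smooth radial function $\chi$ that vanishes near $0$ and equals $1$ for $|x|\ge r_\chi$, as follows.

* In case (i), take $\chi=0$ on $\overline{B_3}$ and $r_\chi=4$, and set $r_1=3$, $r_2=4\lambda$.
* In case (ii), take $r_\chi=r_1-1$.

For $b\in\mathbb R^2$ let $g_b^\tau$ be the flow of $k_b(x)=\chi(x)\,b\wedge x$. Write $g_b=g_b^1$ and put
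$$
\Xi_t(x)=y_t+g_{b(t)}(x).
$$
Every area-preserving diffeomorphism $g$ isotopic to the identity satisfies $(Dg)^{-1}(\xi_h\circ g)=\xi_{h\circ g}$. Hence, by variation of constants, $(Dg_b)^{-1}\partial_tg_{b(t)}$ is the vector field of the Hamiltonian $\int_0^1k_{\dot b}\circ g_b^\tau\,d\tau$. It follows that $\Xi_t(x(t))$ is a particle trajectory if and only if $\dot x=\xi_{H_t}(x)$ almost everywhere, where
$$
H_t(x)=\psi_t(\Xi_t(x))-\dot y_t\wedge g_b(x)-\int_0^1k_{\dot b}(g_b^\tau(x))\,d\tau .
$$
If $|x|\ge r_\chi+|b|$, then $g^\tau_b(x)=x+\tau b$, and therefore
$$
H_t(x)=\psi_t(a+x)-\dot a\wedge x+\tfrac12\,b\wedge(\dot y_t+\dot a). \tag{3}
$$
In case (ii), formula (3) holds on both circles $|x|=r_1$ and $|x|=r_2$, and its last term is independent of $x$. In case (i), it holds on $|x|=r_2$, while on $|x|=3$ we have, for $t\ge0$,
$$H_t(x)=\psi_t(y_t+x)-\dot y_t\wedge x\ge\psi_t(y_t)-6 .$$
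For $t\le0$ and $|x|\le r_2$ we have $|H_t|\le C_0$. In both cases, therefore,
$$
\Lambda:=\int_{-1}^T\Big(\min_{|x|=r_1}H_t-\max_{|x|=r_2}H_t\Big)dt
$$
is at least the integral in the statement minus $C_0$.

**Step 3: the orbit.** In the coordinates $x=\sqrt{2s}\,e^{i\theta}$, the equation $\dot x=\xi_{H_t}(x)$ is the system of Lemma 1. Solutions that start in the annulus $r_1\le|x|\le r_2$ remain in a compact subset of $\mathbb R^2\setminus\{0\}$ for $-1\le t\le T$. Cut $H$ off outside a neighbourhood of this set. By uniqueness of particle trajectories, this does not change the solutions starting in the annulus.

Lemma 1 now gives a solution with $r_1\le|x(-1)|\le r_2$ whose argument increases by at least $2\Lambda/(r_2^2-r_1^2)$. Put $z_t=\Xi_t(x(t))$.

In case (i), $z_{-1}=y_{-1}+x(-1)$. In case (ii), $z_{-1}=x(-1)$. In both cases $|z_{-1}|>1$, so $z_0\notin\overline{\Omega_0}$.

The homotopy $g^\tau_{b(t)}(x(t))$, $0\le\tau\le1$, joins the path $x(t)$ to the path $z_t-y_t$ without meeting $0$. The two argument increments therefore differ only by the changes of argument in $\tau$ at $t=-1$ and $t=T$. These are at most $C_0$, because $|\xi_{k_b}(x)|\le C_0|x|$. Finally, $|w(z_0,y;-1,0)|\le C_0$, since the velocity is uniformly Lipschitz for negative times. Hence $W(y,T)\ge2\Lambda/(r_2^2-r_1^2)-C_0$. ∎

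## 5. From winding to perimeter

An *exit ray* at time $t$ is a closed half-line that meets $\overline{\Omega_t}$ exactly at its endpoint. Put
$$
V(y,t)=\frac12\int_{\partial\Omega_t}\frac{d\mathcal H^1(x)}{|x-y_t|}.
$$
By (1) and Fubini's theorem, $\mathbb E\,V(y,t)\le\operatorname{Per}(\Omega_t)$.

**Proposition 3.** *Let $y\in\Omega_0$ and $0=t_0<\dots<t_n=T$. Suppose that for each $j<n$ there is an exit ray at time $t_j$ such that every particle $z$ lying on it at that time satisfies $w(z,y;t_j,t_{j+1})\le\beta_j$. Then*
$$
W(y,T)\le\sum_{j<n}(\beta_j+3\pi)+V(y,0)+V(y,T)+3\pi .
$$

The partition and the rays may depend on $y$. If $S(y)$ is an integrable upper bound for the sum, averaging gives
$$
\operatorname{Per}(\Omega_T)\ge\mathbb E\,W(y,T)-\mathbb E\,S-C_0 . \tag{4}
$$

*Proof.* Use polar coordinates $(\theta,r)\in\mathbb R\times(0,\infty)$ on the universal cover of $\mathbb R^2\setminus\{y_t\}$, and lift the flow. Let $\mathcal T$ be the shift of $\theta$ by $2\pi$.

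A positively oriented parametrization of $\partial\Omega_0$, transported by the flow, lifts to a curve $\Gamma_t$ with $\Gamma_t(p+1)=\mathcal T\Gamma_t(p)$. Over one period, $\theta$ increases by $2\pi$ and has total variation at most $2V$, where $V=V(y,t)$. Its negative variation over a period is thus at most $V$. Hence
$$
\theta(\Gamma_t(p'))\le\theta(\Gamma_t(p))+V\qquad\text{whenever }p'\le p. \tag{5}
$$

The lift $\mathcal D_t$ of $\mathbb R^2\setminus\Omega_t$ is homeomorphic to a closed half-plane, with boundary $\Gamma_t$. A *cut* is a properly embedded copy $\gamma$ of $[0,\infty)$ in $\mathcal D_t$ that meets $\Gamma_t$ exactly at its endpoint $\Gamma_t(p)$. By the Jordan curve theorem, $\mathcal D_t\setminus\gamma$ has two components. The component $\operatorname{Left}(\gamma)$ contains $\Gamma_t((-\infty,p))$, and $\operatorname{Right}(\gamma)$ contains $\Gamma_t((p,\infty))$. The lifted flow maps cuts to cuts and preserves their sides.

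Call a lift of an exit ray a *straight cut*. The infimum $\theta^-(\gamma)$ and supremum $\theta^+(\gamma)$ of $\theta$ on a straight cut differ by at most $\pi$. We need two facts.

**(a)** *Let $\gamma$ be a straight cut and $Z\in\mathcal D_t$. If $\theta(Z)>\theta^+(\gamma)+V$, then $Z\in\operatorname{Right}(\gamma)$. If $\theta(Z)<\theta^-(\gamma)-V$, then $Z\in\operatorname{Left}(\gamma)$.*

Starting from $Z$, decrease $r$ until $\Gamma_t$ is first reached. This happens because $y_t\in\Omega_t$. The resulting segment lies in $\mathcal D_t\setminus\gamma$, and by (5) its end lies on the asserted half of $\Gamma_t$.

**(b)** *Let $\gamma'$ be a straight cut. Let $\gamma$ be a cut along which $r\to\infty$, with $\sup_\gamma\theta<\theta^-(\gamma')$. Then $\operatorname{Left}(\gamma)\subset\operatorname{Left}(\gamma')$.*

Let $\Gamma_t(p)$ and $\Gamma_t(p')$ be the endpoints of $\gamma$ and $\gamma'$. The set
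$$
\gamma\ \cup\ \{\theta<\theta^-(\gamma'),\ r>\max\nolimits_{\Gamma_t}r\}\ \cup\ \mathcal T^{-1}\gamma'
$$
is connected, lies in $\mathcal D_t\setminus\gamma'$, and contains $\Gamma_t(p'-1)$. It therefore lies in $\operatorname{Left}(\gamma')$, so $p<p'$. Since $\gamma'$ misses $\gamma$, it follows that $\gamma'\subset\operatorname{Right}(\gamma)$. The connected set $\operatorname{Left}(\gamma)$ thus misses $\gamma'$. It contains $\Gamma_t(p-1)\in\operatorname{Left}(\gamma')$, which proves (b).

Now let $Z_t$ be a lifted exterior trajectory. Use the given exit rays at times $t_0,\dots,t_{n-1}$, and any exit ray at time $T$. Choose their lifts $\gamma_j$ successively so that
$$
\theta^-(\gamma_0)-\theta(Z_0)-V(y,0)\in(0,2\pi],\qquad 
\theta^-(\gamma_{j+1})-\theta^+(\gamma_j)-\beta_j\in(0,2\pi].
$$
By (a), $Z_0\in\operatorname{Left}(\gamma_0)$. On the image of $\gamma_j$ at time $t_{j+1}$ we have $\theta\le\theta^+(\gamma_j)+\beta_j$, and $r\to\infty$ because $|u|\le1$. By (b) and induction, $Z_{t_j}\in\operatorname{Left}(\gamma_j)$ for every $j$. Applying (a) at time $T$ gives
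$$
\theta(Z_T)\le\theta^+(\gamma_n)+V(y,T)\le\theta(Z_0)+V(y,0)+3\pi+\sum_{j<n}(\beta_j+3\pi)+V(y,T).\qquad∎
$$

**Short steps.** One choice of ray is always available. Take a point of $\overline{\Omega_t}$ farthest from $y_t$. Its distance $d$ from $y_t$ is at least $\max(1,\frac12\operatorname{diam}\Omega_t)$. The half-line from this point directed away from $y_t$ is an exit ray.

Relative speeds are at most $2$. So for a particle $z$ on this ray, the vector $z_\tau-y_\tau$ changes by at most half its length within time $d/4$, and its argument changes by at most $\pi/6$. Hence
$$
\text{one may take }\beta_j=1\quad\text{whenever}\quad t_{j+1}-t_j\le\max\big(\tfrac14,\tfrac18\operatorname{diam}\Omega_{t_j}\big). \tag{6}
$$

## 6. Proof of Theorem A

Put $M=1+\log\ell$ and $D=|y_t-y'_t|$. For every $x$,
$$
\mathbb E'\log^+\frac1{|x-y_t'|}\le\frac1\pi\int_B\log\frac1{|x'|}\,dx'=\frac12 . \tag{7}
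$$
Hence $0\le\mathbb E\log^+D\le\log\ell+\frac12$. This gives $M\ge\frac12$ and
$$
\mathbb P(D>r)\le\frac M{\log r}\qquad(r>1). \tag{8}
$$

### 6.1. Slowly moving centres

Particles can move with speed of order $1$. The next lemma follows them, to within distance $2\lambda$, by points whose average speed is of order $M/\lambda$.

**Lemma 4.** *Let $\lambda\ge4$. There is a function $a(t,y)=y_t+b(t,y)$ on $[0,\infty)\times\overline{\Omega_0}$, with $a$ and $\dot a$ continuous, such that for every $t$*
$$
|b|\le2\lambda,\qquad |\mathbb E\,b\wedge\dot y_t|\le\frac14,\qquad \mathbb E|\dot a|\le\frac{CM}\lambda .
$$

*Proof.* We treat the two coordinates separately. Let $X(y)$ be one coordinate of $y_t$. A prime on a function of $y$ means evaluation at $y'$. The Biot–Savart law reads $\dot y_t=\frac12\mathbb E'[(y_t-y'_t)^\perp/D^2]$. Its kernel is antisymmetric, so for bounded scalar $\eta$ and bounded vector-valued $b$,
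$$
|\mathbb E\,\eta\dot X|\le\frac14\,\mathbb E\frac{|\eta-\eta'|}D,\qquad |\mathbb E\,b\wedge\dot y_t|\le\frac14\,\mathbb E\frac{|b-b'|}D. \tag{9}
$$

**Construction.** Define the corresponding coordinate $Y$ of $a$ by the equation
$$
X=Y+\lambda\,\mathbb E'\tanh\big(\lambda^3(Y-Y')\big). \tag{10}
$$
The right side defines a smooth map of the Banach space $C(\overline{\Omega_0})$ into itself. Its derivative is $I+\mathcal L$, where
$$
\mathcal L\eta=\mathbb E'[k\,(\eta-\eta')],\qquad k(y,y')=\lambda^4\operatorname{sech}^2\big(\lambda^3(Y-Y')\big).
$$
The equation $(I+\mathcal L)\eta=\varphi$ is equivalent to $\eta=(\varphi+\mathbb E'[k\eta'])/(1+\mathbb E'k)$. The right side is a contraction in the supremum norm, and it preserves the ball of radius $\|\varphi\|_\infty$. So $I+\mathcal L$ is invertible, with inverse of norm at most $1$, both on $C(\overline{\Omega_0})$ and on $L^\infty(\Omega_0)$.

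Hadamard's global inverse theorem states that a $C^1$ map of Banach spaces whose derivative has a uniformly bounded inverse is a diffeomorphism. Hence (10) has a unique solution $Y$. It is $C^1$ in $t$, and $(I+\mathcal L)\dot Y=\dot X$.

At a fixed time, (10) says that $X=\Theta(Y)$, where
$$\Theta(v)=v+\lambda\,\mathbb E'\tanh(\lambda^3(v-Y'))$$
has derivative at least $1$. Thus $Y$ is an increasing $1$-Lipschitz function of $X$, and $Y-X$ is also a $1$-Lipschitz function of $X$. Moreover $|Y-X|\le\lambda$. Combining the two coordinates gives $|b|\le2\lambda$ and $|b-b'|\le D$. With (9), this proves the first two estimates.

**Duality.** Let $\eta=(I+\mathcal L)^{-1}\operatorname{sgn}\dot Y$. Then $|\eta|\le1$. Testing the equation for $\eta$ against $\eta$ gives
$$
\mathbb E\eta^2+\tfrac12\mathbb E[k(\eta-\eta')^2]\le1 .
$$
Call a pair $(y,y')$ *near* if $|Y-Y'|\le\lambda^{-3}$, and *far* otherwise. On near pairs $k\ge\lambda^4/3$, so by Cauchy–Schwarz
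$$\mathbb E[\mathbf 1_{\rm near}|\eta-\eta'|]\le\sqrt6\,\lambda^{-2}.$$
Also $\mathbb E[D^{-1}\mathbf 1_{D<1/\lambda}]\le2/\lambda$. Since $\mathcal L$ is symmetric, $\mathbb E|\dot Y|=\mathbb E\,\eta\dot X$. Therefore (9) gives
$$
\mathbb E|\dot Y|\le\frac C\lambda+\frac12\,\mathbb E\Big[\mathbf 1_{\rm far}\min\Big(\lambda,\frac1{|X-X'|}\Big)\Big]. \tag{11}
$$

**Far pairs.** Let $F$ be the distribution function of $X$. It is continuous. Suppose that $Y-Y'>\lambda^{-3}$. The quantity
$$\tanh(\lambda^3(Y-v))-\tanh(\lambda^3(Y'-v))$$
is nonnegative for every $v$, and is at least $\tanh1>\frac12$ for $v\in[Y',Y]$. Subtract the two instances of (10), and use that $Y$ is an increasing function of $X$. This gives
$$
|X-X'|\ge\frac\lambda2|F(X)-F(X')|\qquad\text{on far pairs}.
$$
The variables $F(X)$ and $F(X')$ are independent and uniform on $(0,1)$. Also $X=X^*(F(X))$ almost surely, where $X^*$ is the quantile function. Hence the last term of (11) is at most
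$$
\int_0^1\min\Big(\lambda,\frac2{\lambda h}\Big)|G_h|\,dh,\qquad G_h=\Big\{v\in(0,1-h):X^*(v+h)-X^*(v)\ge\frac{\lambda h}2\Big\}.
$$

By (8), there is $x_*\in\mathbb R$ with $\mathbb P(|X-x_*|>\sqrt\lambda)\le2M/\log\lambda$. Let $\widetilde X$ be $X^*$ truncated to the interval $[x_*-\sqrt\lambda,x_*+\sqrt\lambda]$. It is nondecreasing, and
$$
\int_0^{1-h}\big(\widetilde X(v+h)-\widetilde X(v)\big)dv=\int_{1-h}^1\widetilde X-\int_0^h\widetilde X\le2h\sqrt\lambda .
$$
By Markov's inequality,
$$
|G_h|\le\frac{4M}{\log\lambda}+\frac4{\sqrt\lambda}\le\frac{CM}{\log\lambda}.
$$
Finally, $\int_0^1\min(\lambda,2/(\lambda h))\,dh\le C\lambda^{-1}\log\lambda$. Hence $\mathbb E|\dot Y|\le CM/\lambda$. ∎

### 6.2. Conclusion

*Proof of Theorem A.* Apply Proposition 2(i) with the centres of Lemma 4, and average over $y$. First,
$$\mathbb E\,\psi_t(y_t)=-\tfrac12\log\ell\ge-\tfrac12M.$$
Next, (7) gives $\psi_t(x)\le\frac14-\frac12\mathbb E'\log^+|x-y'_t|$. If $|x-a|=4\lambda$, then $|x-y_t|\ge2\lambda$, so $|x-y_t'|\ge\lambda$ whenever $D\le\lambda$. By (8),
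$$
\mathbb E\max_{|x|=4\lambda}\psi_t(a+x)\le\frac14-\frac{\log\lambda}2\,\mathbb P(D\le\lambda)\le\frac14-\frac{\log\lambda}2+\frac M2 .
$$
By Lemma 4 and $M\geq\frac12$, the averaged integrand in Proposition 2(i) is therefore at least $\frac12\log\lambda-C_1M$, where $C_1>0$ is absolute.

Choose $\log\lambda=(2C_1+4)M$. Then $\lambda\geq4$ and the averaged integrand is at least $1$. Consequently
$$
\mathbb E\,W(y,T)\ge\frac T{8\lambda^2}-C_0 . \tag{12}
$$

In Proposition 3 take $t_{j+1}=\min(T,\,t_j+\frac18\operatorname{diam}\Omega_{t_j})$. By (6) we may take $\beta_j=1$. The diameter is $2$-Lipschitz in time, so every step except possibly the last contributes at least $\frac1{10}$ to $\int_0^T dt/\operatorname{diam}\Omega_t$. Since $10(3\pi+1)<105$, we may take
$$
S=11+105\int_0^T\frac{dt}{\operatorname{diam}\Omega_t}.
$$
Let $N=4C_1+23$. Then $\rho=e^{NM}=e^{15M}\lambda^2\ge1680\lambda^2$, so $1/(8\lambda^2)\ge210/\rho$. The theorem follows from (4) and (12). ∎

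*Proof of Corollary B.* For a patch of arbitrary area, define $\ell$ and $\sigma$ using its dilate of area $\pi$. By Theorem A, it suffices to show that $\mathcal U=\{\sigma>(e\ell)^N\}$ is open and dense.

The area is $d_p$-continuous. So is $\ell$, because $\int_\Omega|\log|x-x'||\,dx'$ is bounded by a constant times $1+|x|^p$, uniformly for $\Omega$ in a $d_p$-bounded set. By Fatou's lemma, $\sigma$ is lower semicontinuous. Hence $\mathcal U$ is open.

For density, fix $q\in(p,2)$. Given a patch, attach a smooth finger of length $n$ and width comparable to $n^{-1-q}$, directed radially outward from a boundary point of maximal modulus. The change in $d_p$ is $O(n^{p-q})$, which tends to $0$. In particular $\ell$ stays bounded. On the other hand, $\sigma^2\gtrsim n^{2-q}\to\infty$. So the modified patch lies in $\mathcal U$ for large $n$. ∎

## 7. Patches near the disk

### 7.1. Any persistent protrusion suffices

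**Proposition 5.** *Let $R>1$ and $0<c<\frac12(1-R^{-2})$. There is $\varepsilon=\varepsilon(R,c)>0$ with the following property. If $|\Omega_t\triangle B|\le\varepsilon$ and $\Omega_t\not\subset B_R$ for all $t\ge0$, then $\operatorname{Per}(\Omega_T)\ge cT-C_0$ for all $T\geq0$.*

*Proof.* Choose $1<r_1<r_2<R'<R$ with $r_2\le2$ and $\frac1{2r_2^2}-\frac1{2R'^2}>c$. Then choose a positive integer $\Delta$ such that
$$\frac1{2r_2^2}-\frac1{2R'^2}-\frac{4\pi}\Delta>c .$$
Below, $o(1)$ refers to $\varepsilon\to0$ with these parameters fixed.

The disk has velocity $u_*(x)=x^\perp/(2\max(1,|x|^2))$, and its stream function equals $-\frac12\log|x|$ outside $B$. By (1), $|u_t-u_*|\le\sqrt\varepsilon$. Also $\mathbb P(|y_t|>1)\le\varepsilon$.

Apply Proposition 2(ii). Since $I-\Pi$ is $1$-Lipschitz, $|\dot a|\le1$, so the integrand is always at least $-8$. At almost every time with $|y_t|\le1$ we have $a=\dot a=0$, and the integrand is at least
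$$
\frac12\log\frac{r_2}{r_1}-4\sqrt\varepsilon\ \ge\ \frac{r_2^2-r_1^2}{4r_2^2}-4\sqrt\varepsilon .
$$
Hence
$$\mathbb E\,W(y,T)\ge\Big(\frac1{2r_2^2}-o(1)\Big)T-C_0 .$$

To apply Proposition 3, divide $[0,T]$ into blocks of length $\Delta$, the last possibly shorter. Consider a block starting at time $t$.

Suppose $|y_t|\le1$. Use the block as a single step, with the radial exit ray from a point of $\overline{\Omega_t}$ of maximal modulus. Radial speeds are at most $\sqrt\varepsilon$. So for small $\varepsilon$, every particle $z$ on this ray satisfies $|z_\tau|>R'>|y_\tau|$ throughout the block. Its angular velocity about the origin is at most $\frac1{2R'^2}+\sqrt\varepsilon$. In complex notation, $\arg(1-y_\tau/z_\tau)$ stays in $(-\frac\pi2,\frac\pi2)$. We may therefore take
$$\beta_j=\Big(\frac1{2R'^2}+\sqrt\varepsilon\Big)\Delta+\pi.$$

Suppose instead $|y_t|>1$. Divide the block into at most $4\Delta$ steps of length at most $\frac14$. By (6), they contribute at most $42\Delta$ to the sum in Proposition 3.

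Altogether,
$$
\mathbb E\,S\le(T+\Delta)\Big(\frac1{2R'^2}+\frac{4\pi}\Delta+\sqrt\varepsilon+42\varepsilon\Big).
$$
For small $\varepsilon$, (4) gives the result. ∎

### 7.2. The conserved quantities force a protrusion

Let $\Omega$ be $m$-admissible, and put $f=\mathbf 1_\Omega-\mathbf 1_B$ and $r=|x|$. We have $\int_B\log|x-x'|\,dx'=\frac\pi2U(r)$, where $U=r^2-1$ for $r\le1$ and $U=\log r^2$ for $r\ge1$. Expanding the definitions and using $\int f=0$ gives
$$
\pi J=\int|r^2-1|\,|f|,\qquad 
\delta=\frac1\pi\int Uf-\frac{Q(f)}{\pi^2}, \tag{13}
$$
where
$$Q(f)=\iint f(x)f(x')\log\frac1{|x-x'|}\,dx\,dx'.$$
The logarithmic kernel is positive definite on functions of mean zero, so $Q(f)\ge0$. From (13),
$$
J-\delta=\frac1\pi\int_{\Omega\setminus B}(r^2-1-\log r^2)+\frac{Q(f)}{\pi^2}. \tag{14}
$$

**Lemma 6.** *Let $\kappa<1-\frac1m$. There is $R=R(m,\kappa)>1$ such that every $m$-admissible patch $\Omega\subset B_R$ other than $B$ satisfies $\delta>\kappa J$.*

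*Proof.* Assume $R\le2$. Since $\|f\|_1\le2\pi(R^2-1)$, we have $0<J\le6(R^2-1)$. Since $x-\log(1+x)\le x^2/2$ for $x\geq 0$, the first term on the right of (14) is at most $\frac12(R^2-1)J$. It remains to estimate $Q(f)$.

Put $g_\pm(\theta)=\int_0^\infty f_\pm(re^{i\theta})\,r\,dr$. In the variable $s=(r^2-1)/2$ we have $r\,dr=ds$. A subset of a half-line $\{\pm s\ge0\}$ of length $g$ satisfies $\int2|s|\,ds\ge g^2$. Hence
$$
\int_0^{2\pi}(g_+^2+g_-^2)\,d\theta\le\pi J,\qquad\text{and so}\qquad \|f\|_2^2=\|f\|_1\le C\sqrt J. \tag{15}
$$

Fix $0<\eta<\frac12$. Put
$$f_1=f\,\mathbf 1_{|r-1|\le\eta},\qquad f_2=f-f_1,\qquad g(\theta)=\int_0^\infty f_1(re^{i\theta})\,r\,dr.$$
Then $\|f_2\|_1\le\pi J/\eta$. Also $|g|\le\max(g_+,g_-)$, so $\int g^2\le\pi J$. The logarithm is locally square integrable, so
$$
|Q(f)-Q(f_1)|\le C\|f_2\|_1\|f\|_2\le C\eta^{-1}J^{5/4}.
$$
Define
$$
e_\eta=\int_0^{2\pi}\ \sup_{|r-1|,|r'-1|\le\eta}\Big|\log\frac{|re^{i\alpha}-r'|}{|e^{i\alpha}-1|}\Big|\,d\alpha .
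$$
In this range $\frac12|e^{i\alpha}-1|\le|re^{i\alpha}-r'|\le3$. By dominated convergence, $e_\eta\to0$ as $\eta\to0$. By Young's convolution inequality and (15), $Q(f_1)$ differs by at most $2\pi e_\eta J$ from
$$
\iint g(\theta)g(\theta')\log\frac1{|e^{i\theta}-e^{i\theta'}|}\,d\theta\,d\theta'=\sum_{n\ne0}\frac{|\hat g(n)|^2}{2|n|},\qquad \hat g(n)=\int_0^{2\pi}g\,e^{-in\theta}d\theta .
$$
If $m\ge3$, symmetry gives $\hat g(n)=0$ for $0<|n|<m$. If $m=2$, the condition $\int xf=0$ gives
$$|\hat g(\pm1)|\le\int|1-r||f_1|+2\|f_2\|_1\le CJ/\eta.$$
In both cases,
$$
\Big|Q(f)-\sum_{|n|\ge m}\frac{|\hat g(n)|^2}{2|n|}\Big|\le C\big(e_\eta+\eta^{-2}J^{1/4}\big)J. \tag{16}
$$
By Parseval's identity, $\sum|\hat g(n)|^2\le2\pi^2J$. So the sum in (16) is at most $\pi^2J/m$. Therefore
$$
1-\frac\delta J\le\frac1m+\frac{R^2-1}2+Ce_\eta+C\eta^{-2}(R^2-1)^{1/4}.
$$
Choose first $\eta$ and then $R$ so that the right side is less than $1-\kappa$. ∎

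### 7.3. Proofs of Theorem C and Corollary D

We use the following stability theorem of Brownfield [1, Theorem 1.3], which rests on an inequality of Frank and Lieb [8]. *If $|\Omega_0|=\pi$, $\int_{\Omega_0}x\,dx=0$ and $\int_{\Omega_0}|x|^2dx\le I$, then*
$$
|\Omega_t\triangle B|^4\le C(I)\,\delta\qquad\text{for all }t. \tag{17}
$$

*Proof of Theorem C.* Take $\delta_0\le\frac14$, so that $\ell\le1$. If $\sigma\ge e^N$, Theorem A gives the conclusion with $c=105e^{-N}$.

Otherwise $\int_{\Omega_0}|x|^2\le\frac\pi2e^{2N}$. By (17), $\sup_t|\Omega_t\triangle B|$ is then as small as we wish once $\delta_0$ is small. Admissibility, $\delta$ and $J>0$ are conserved, so Lemma 6 gives $\Omega_t\not\subset B_{R(m,\kappa)}$ for all $t$. Proposition 5 gives the conclusion.

For sharpness we use the following result of Burbea [2] and Hmidi, Mateu and Verdera [9]. For each $m\ge2$ there are $m$-fold symmetric, rigidly rotating patches with smooth boundary $r=1+\alpha\cos m\theta+o(\alpha)$, uniformly in $\theta$ as $\alpha\to0$. For $m=2$ these are Kirchhoff's ellipses. Dilating them to area $\pi$ preserves this expansion, and their perimeter is constant in time.

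For these patches and fixed $\eta$, we have $g=\alpha\cos m\theta+o(\alpha)$ and $J=\alpha^2+o(\alpha^2)$. The sum in (16) equals $\pi^2\alpha^2/m+o(\alpha^2)$, and the first term on the right of (14) is $o(J)$. Letting $\alpha\to0$ and then $\eta\to0$ shows that $\delta\to0$ and $\delta/J\to1-\frac1m$. So the statement fails for every $\kappa>1-\frac1m$. ∎

*Proof of Corollary D.* Put $h(\theta)=\frac4m(\cos^{2n}(m\theta/2)-c_n)$, so that $\Omega_0=\{r^2<1+2h\}$. The function $h$ has mean zero and satisfies $-\frac14\le h\le\frac12$. Thus $\Omega_0$ is an $m$-admissible patch with analytic boundary.

In the variable $s=(r^2-1)/2$ we have $U=2s$ for $s\le0$, and $U=\log(1+2s)\le2s-s^2$ for $0\le s\le\frac12$. By (13) and $Q(f)\ge0$,
$$
\pi J=\int h^2\,d\theta,\qquad \pi\delta\le\int h^2\,d\theta-\frac13\int h_+^3\,d\theta\le\int h^2\,d\theta-\frac13\int h^3\,d\theta .
$$
Since $c_n\sim(\pi n)^{-1/2}$, as $n\to\infty$ we have $J\to0$ and
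$$
\frac{\int h^3}{3\int h^2}=\frac4{3m}\cdot\frac{c_{3n}-3c_nc_{2n}+2c_n^3}{c_{2n}-c_n^2}\ \longrightarrow\ \frac4{3m}\sqrt{\frac23}>\frac{1.05}m .
$$
So Theorem C applies with $\kappa=1-1.05/m$ for all large $n$.

On the boundary, $-8c_n/m\le r-1\le4/m$, and $c_n\le\frac12$. The radius has $2m$ intervals of monotonicity, and $\int r\,d\theta\le2\pi$ by Cauchy–Schwarz. Therefore, for large $n$,
$$
\operatorname{Per}(\Omega_0)\le\int_0^{2\pi}\Big(r+\Big|\frac{dr}{d\theta}\Big|\Big)d\theta\le2\pi+8+16c_n<15 .\qquad∎
$$
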